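\documentclass[a4paper,11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gr}{Gr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Graded cluster algebras and the denominator conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fomin and Zelevinsky conjectured that a cluster monomial is determined by its denominator vector, and Gyoda and Yurikusa conjectured that a cluster is determined by its $F$-matrix.

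We disprove both conjectures. Along suitable infinite sequences of mutations, the denominator vector and the $f$-vector agree with the degree for a single grading, and so depend linearly on the index. In our examples this linear map has a kernel.

We obtain one cluster algebra of rank seven in which arbitrarily many cluster variables share both their denominator vector and their $f$-vector, and one of rank six in which two different clusters share both their denominator matrix and their $F$-matrix. For cluster monomials, the denominator conjecture also fails for the Grassmannians $\Gr(k,n)$ with $4\leq k\leq n-4$.
\end{abstract}

\section{Introduction}

Denominator vectors are the oldest labels for cluster variables. They were introduced together with the Laurent phenomenon \cite{FZ1}, and in finite type, for a suitable initial seed, they identify the cluster variables with the almost positive roots \cite{FZ2}. Fomin and Zelevinsky conjectured that, for any initial seed, different cluster monomials have different denominator vectors (\cite[Conjecture~4.17]{FZ-CDM}, \cite[Conjecture~7.6]{FZ4}). This is known as the \emph{denominator conjecture}. A weaker form makes the same assertion for cluster variables only.

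The conjecture holds in rank two \cite{SZ}, and for acyclic initial quivers by work of Caldero and Keller \cite{CK}. For arbitrary seeds of finite type, Geng and Peng treated cluster variables in the simply-laced case \cite{GengPeng}, and Fu and Geng proved the full statement \cite{FuGeng}. In rank three, Lee, Li and Schiffler recover a cluster variable from its denominator vector by way of its Newton polytope \cite{LLS}. Yurikusa has proved the conjecture for various triangulated surfaces \cite{Yurikusa}.

A close relative of the denominator vector is the $f$-vector, which records the degrees of the $F$-polynomial. The $f$-vectors of a cluster form its $F$-matrix \cite{FujiwaraGyoda}. Coincidences of $f$-vectors do occur on punctured surfaces (see \cite{GY,Yurikusa}). Nevertheless, Gyoda and Yurikusa proved that for surfaces a cluster is determined by its $F$-matrix, and conjectured that this always holds \cite{GY}. Gyoda confirmed this \emph{uniqueness conjecture} in finite type and in rank two \cite{Gyoda}.

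Our aim is to show that both conjectures are false, and that there is no bound on the failure of the first, even for cluster variables in one fixed cluster algebra. We express our computations in terms of the principle, developed by Grabowski \cite{Grabowski} and by Grabowski and Pressland \cite{GP}, that a degree is a linear function of the index and is compatible with mutation. Denominator vectors are not degrees, since they obey a recursion involving a maximum. However, subtracting a grading does not alter this recursion. A grading that matches the denominators on one seed therefore goes on matching them under a simple sign condition (Proposition~\ref{p:adapted}). While it does so, two variables whose indices differ by an element of the kernel of the grading have the same denominator.

We apply this to the quivers of the $Q$-systems of types $\mathsf{A}_2$ and $\mathsf{A}_3$ \cite{Kedem}, enlarged by one or two vertices. These quivers contain two double arrows, along which the index grows in different directions while the denominator grows in the same direction. Trading mutations at one double arrow for mutations at the other gives our main result, Theorem~\ref{t:main}. All statements about denominators hold for every choice of coefficients.

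The last section gives smaller examples, and treats Grassmannians. The examples there involving only cluster monomials need just three rounds of mutation. They may well have been noticed before, and we claim no priority for them. We do not know of an earlier version of either part of Theorem~\ref{t:main}. We leave open the case of an acyclic cluster algebra with a non-acyclic initial seed, and the case of cluster variables in Grassmannians.

\section{Preliminaries}

Let $Q$ be a quiver with vertex set $I$, without loops or $2$-cycles, and let $b_{il}$ be the number of arrows $i\to l$ minus the number of arrows $l\to i$. We call $b_{il}$ the signed number of arrows from $i$ to $l$. Unless stated otherwise we use principal coefficients \cite{FZ4}. Thus there are initial cluster variables $x_l$ and frozen variables $y_l$ for $l\in I$, and one arrow $y_l\to x_l$ for each $l$. We name the vertices of a seed after their variables, and the words cluster and cluster variable refer to unfrozen variables only.

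The exchange relation at a cluster variable $z$ of any seed is
\[ zz'=M^{\mathrm{in}}+M^{\mathrm{out}}, \]
where $M^{\mathrm{in}}$ is the product of the tails of the arrows ending at $z$, and $M^{\mathrm{out}}$ is the product of the heads of the arrows starting at $z$. We write $e_l$ for the standard basis vectors of $\Z^I$, and $[a]_+=\max(a,0)$. Maxima and inequalities of vectors are taken componentwise.

\subsection{Gradings and the index}

Following \cite[\S2.1]{GP}, a grading of a seed by an abelian group $\A$ gives each variable a degree in $\A$ in such a way that $M^{\mathrm{in}}$ and $M^{\mathrm{out}}$ have equal degree at every unfrozen vertex. With principal coefficients, the degrees of the $x_l$ may be chosen freely.

\begin{definition}
For $G\in\A^I$, let $\deg_G$ be the grading with $\deg_G(x_l)=G_l$ and $\deg_G(y_l)=-\sum_i b_{il}G_i$. When $\A=\Z^I$ and $G_l=e_l$, we call this degree the \emph{index} and denote it by $\ind$.
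\end{definition}

The index is the $g$-vector of \cite[\S6]{FZ4}. For $\theta\in\Z^I$ we put $\theta\cdot G=\sum_l\theta_lG_l$.

\begin{proposition}[{\cite[\S6]{FZ4}, \cite[\S2]{GP}}]\label{p:graded}
Let $G\in\A^I$.
\begin{enumerate}[label=(\roman*)]
\item Every cluster variable $z$ is homogeneous, and $\deg_G(z)=\ind(z)\cdot G$.
\item In every exchange relation, $\deg_G(z)+\deg_G(z')=\deg_G(M^{\mathrm{in}})=\deg_G(M^{\mathrm{out}})$. \qed
\end{enumerate}
\end{proposition}

\subsection{Denominator vectors and $f$-vectors}

Let $z$ be a non-zero subtraction-free rational function in the $x_l$ and $y_l$. Let $d_l(z)$ be its order of pole along $x_l=0$, and let $f_l(z)$ be its degree in $y_l$. For a cluster variable, $d(z)=(d_l(z))_l$ is the \emph{denominator vector} and $f(z)=(f_l(z))_l$ is the \emph{$f$-vector}. The denominator matrix and the $F$-matrix of a cluster have these vectors as their columns.

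We handle the two together. From now on, put
\[ \A=\Z^I\oplus\Z^I,\qquad h(z)=(d(z),f(z))\in\A, \]
so that $h(x_l)=(-e_l,0)$ and $h(y_l)=(0,e_l)$. The function $h$ turns products into sums. Leading coefficients of subtraction-free expressions cannot cancel, so it also turns sums into maxima. Hence every exchange relation gives
\begin{equation}\label{eq:trop}
h(z)+h(z')=\max\bigl(h(M^{\mathrm{in}}),h(M^{\mathrm{out}})\bigr).
\end{equation}

\begin{remark}\label{r:coeffs}
The recursion for $d$ contained in \eqref{eq:trop} is valid for every choice of coefficients, and does not involve them \cite[\S7]{FZ4}. We may also apply it with any other seed in place of the initial one, and we then speak of \emph{local} denominator vectors. If two sequences of mutations produce different local denominator vectors for some seed, then they produce different cluster variables, whatever the coefficients. This is how we tell variables apart.
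\end{remark}

We use one case in which the denominator conjecture is true.

\begin{proposition}[{\cite[Theorem~1.9]{FZ2}}]\label{p:finite}
Suppose that the unfrozen part of the quiver of a seed is a Dynkin diagram in which every vertex is a sink or a source. Then, for any coefficients, different cluster variables have different denominator vectors with respect to that seed. \qed
\end{proposition}

\section{Gradings adapted to denominators}

We begin with the general comparison between $h$ and a grading, and then construct quivers to which it applies.

\begin{definition}
Let $G\in\A^I$. For a homogeneous subtraction-free element $z$, put $E(z)=h(z)-\deg_G(z)$. We say that $G$ is \emph{adapted} to a seed if $E(z)=0$ for every cluster variable $z$ of that seed.
\end{definition}

On such a seed we have $h(z)=\ind(z)\cdot G$.

\begin{proposition}\label{p:adapted}
Let $G$ be adapted to a seed $\Sigma$, and let $z$ be a cluster variable of $\Sigma$. Suppose that $M^{\mathrm{out}}$ contains no frozen variables, and let $Y$ be the product of the frozen factors of $M^{\mathrm{in}}$.
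\begin{enumerate}[label=(\roman*)]
\item The variable $z'$ obtained by mutating at $z$ satisfies $h(z')=\ind(z')\cdot G+\max(E(Y),0)$.
\item The grading $G$ is adapted to the mutated seed if and only if $E(Y)\leq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{p:graded}(ii), the three terms of the exchange relation have a common degree. Subtracting it from \eqref{eq:trop} gives
\[ E(z)+E(z')=\max\bigl(E(M^{\mathrm{in}}),E(M^{\mathrm{out}})\bigr). \]
Since $E$ is additive on products and vanishes on the cluster of $\Sigma$, this says that $E(z')=\max(E(Y),0)$. Both parts follow, using Proposition~\ref{p:graded}(i).
\end{proof}

\begin{definition}\label{d:quivers}
For $r\in\{2,3\}$, let $Q_r$ be the quiver with vertices $u$ and $x_{p,0},x_{p,1}$ for $1\leq p\leq r$, and with arrows
\begin{align*}
&x_{p,0}\rightrightarrows x_{p,1} &&\text{for all } p,\\
&x_{q,1}\to x_{p,0} &&\text{for } |p-q|=1,\\
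&x_{p,1}\to u\to x_{p,0} &&\text{for } p\in\{1,r\}.
\end{align*}
Let $Q_r^+$ be obtained from $Q_r$ by adding a vertex $v$ and an arrow $u\to v$.
\end{definition}

We write $y_{p,\varepsilon}$ and $e_{p,\varepsilon}$ for the frozen variable and the basis vector attached to $x_{p,\varepsilon}$. Coordinates in $\Z^I$ are listed in the order
\[ (x_{1,0},\dots,x_{r,0};\ x_{1,1},\dots,x_{r,1};\ u). \]
The next three statements hold for both $Q_r$ and $Q_r^+$; for $Q_r$, ignore all mention of $v$. Let $\Sigma_0$ be the initial seed.

\begin{lemma}\label{l:belt}
For $n\geq0$ there are seeds $\Sigma_n$, with cluster variables $x_{p,n}$, $x_{p,n+1}$, $u$ and $v$, such that $\Sigma_{n+1}$ is obtained from $\Sigma_n$ by mutating at $x_{1,n},\dots,x_{r,n}$. They have the following properties.
\begin{enumerate}[label=(\roman*)]
\item The unfrozen part of the quiver of $\Sigma_n$ is that of Definition~\ref{d:quivers}, with second subscripts $0,1$ replaced by $n,n+1$.
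\item The signed numbers of arrows from $y_{p,0},y_{p,1}$ to $x_{p,n}$ are $n+1,n$, and those to $x_{p,n+1}$ are $-n,1-n$. The only other arrows at frozen vertices are $y_u\to u$ and $y_v\to v$.
\item Put $Y_{p,n}=y_{p,0}^{n+1}y_{p,1}^{n}$ and $x_{0,n}=x_{r+1,n}=u$. Then
\begin{equation}\label{eq:Q}
x_{p,n}x_{p,n+2}=Y_{p,n}\,x_{p-1,n+1}x_{p+1,n+1}+x_{p,n+1}^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is read off from (i) and (ii), which we prove by induction. The vertices $x_{p,n}$ are pairwise non-adjacent, and the only arrows leaving $x_{p,n}$ are the two arrows to $x_{p,n+1}$. So mutation at $x_{p,n}$ reverses the arrows there and, for each arrow $z\to x_{p,n}$, adds two arrows $z\to x_{p,n+1}$.

For $|p-q|=1$, the new arrows $x_{q,n+1}\rightrightarrows x_{p,n+1}$ cancel those created by mutating at $x_{q,n}$. For $p\in\{1,r\}$, the new arrows $u\rightrightarrows x_{p,n+1}$ cancel against $x_{p,n+1}\to u$ and leave one arrow $u\to x_{p,n+1}$. The signed numbers of arrows from $y_{p,0},y_{p,1}$ to $x_{p,n+1}$ become $-n+2(n+1)=n+2$ and $1-n+2n=n+1$. This proves (i) and (ii) for $n+1$.
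\end{proof}

Equation \eqref{eq:Q} is the $Q$-system of type $\mathsf{A}_r$ with coefficients, in which both boundary values equal $u$. Max-plus versions of such systems are studied in \cite{GalPyl}. The one we need can be solved directly.

\begin{lemma}\label{l:table}
The $u$- and $v$-coordinates of $d(x_{p,n})$ and $f(x_{p,n})$ vanish. Fix $q$ and $\varepsilon$, put $m=n-\varepsilon$, and let $t_p(m)$ be the $x_{q,\varepsilon}$-coordinate of either $d(x_{p,n})$ or $f(x_{p,n})$. Then $(t_1(m),\dots,t_r(m))$ is given by the following table and by the symmetry $(p,q)\mapsto(r+1-p,r+1-q)$.
\[
\begin{array}{l|ccc}
 & m=1 & m=2 & m\geq3\\ \hline
r=2,\ q=1,\ d\text{ or }f & (0,0) & (1,0) & (m-1,\,m-2)\\
r=3,\ q=1,\ d\text{ or }f & (0,0,0) & (1,0,0) & (m-1,\,m-2,\,m-3)\\
r=3,\ q=2,\ d & (0,0,0) & (0,1,0) & (m-2,\,m-1,\,m-2)\\
r=3,\ q=2,\ f & (0,0,0) & (0,1,0) & (m-2,\,2m-4,\,m-2)
\end{array}
\]
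\end{lemma}

\begin{proof}
The first claim follows by induction from \eqref{eq:trop} and \eqref{eq:Q}: in these coordinates, the maximum is that of $0$ and a non-positive number.

Put $\kappa=0$ for $d$ and $\kappa=1$ for $f$. Then $t_p(0)=(\kappa-1)\delta_{pq}$ and $t_p(1)=0$. When $\varepsilon=1$, the second equality comes from \eqref{eq:Q} with $n=0$, in which $y_{q,1}$ does not occur and $x_{q,1}$ divides at most one of the two monomials. For $m\geq1$ we have
\[ t_p(m+1)+t_p(m-1)=\max\bigl(\kappa m\,\delta_{pq}+t_{p-1}(m)+t_{p+1}(m),\ 2t_p(m)\bigr), \]
where $t_0=t_{r+1}=0$. The steps $m=1,2$ give the values in the table at $m=2,3$. The step $m=3$ gives $(3,2)$, $(3,2,1)$, $(2,3,2)$ and $(2,4,2)$ in the four rows, again as claimed.

For $m\geq4$, substitute the last column. The excess of the second argument of the maximum over the first is, row by row,
\[ ((1-\kappa)m,\ m-3),\quad ((1-\kappa)m,\ 0,\ m-4),\quad (m-3,\ 2,\ m-3),\quad (0,\ m-4,\ 0). \]
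All of these are non-negative. So $t_p(m+1)=2t_p(m)-t_p(m-1)$, which completes the induction.
\end{proof}

Thus for $n\geq4$ we have $h(x_{p,n+1})-h(x_{p,n})=s_p$, with $s_p\in\A$ independent of $n$. Moreover $s_1=s_r=\one$, where $\one\in\A$ has entry $1$ at every $x_{q,\varepsilon}$, in both summands, and entry $0$ elsewhere. Define $G\in\A^I$ by
\[ G_{p,0}=h(x_{p,4})-4s_p,\qquad G_{p,1}=G_{p,0}+s_p,\qquad G_u=h(u),\qquad G_v=h(v), \]
and put $\theta_p=e_{p,1}-e_{p,0}$.

\begin{proposition}\label{p:G}
The grading $G$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\ind(x_{p,n})=e_{p,0}+n\theta_p$ and $\theta_1\cdot G=\theta_r\cdot G=\one$.
\item For $n\geq4$, it is adapted to $\Sigma_n$, and $E(Y_{p,n})\leq0$ for all $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Applying Proposition~\ref{p:graded}(ii) to \eqref{eq:Q} gives $\ind(x_{p,n})+\ind(x_{p,n+2})=2\ind(x_{p,n+1})$. Also $\theta_p\cdot G=s_p$. This proves (i).

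It follows that $\deg_G(x_{p,n})=G_{p,0}+ns_p$, which equals $h(x_{p,n})$ for $n\geq4$. So $G$ is adapted to $\Sigma_n$, and also to its mutation at $x_{p,n}$. Proposition~\ref{p:adapted}(ii) then gives $E(Y_{p,n})\leq0$.
\end{proof}

So the non-zero vector $\theta_1-\theta_r$ has degree zero. Our main theorem realises its multiples as differences of indices of cluster variables.

\begin{theorem}\label{t:main}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $s\geq4$, the rank seven cluster algebra with initial quiver $Q_3$ has at least $s-3$ different cluster variables with
\begin{align*}
d&=(3s+2,\ 4s,\ 3s+2;\ \ 2s+2,\ 3s,\ 2s+2;\ \ 1),\\
f&=(3s+2,\ 5s-2,\ 3s+2;\ \ 2s+2,\ 3s,\ 2s+2;\ \ 1).
\end{align*}
\item The rank six cluster algebra with initial quiver $Q_2^+$ has two different clusters with a bijection between them that preserves both denominator vectors and $f$-vectors.
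\end{enumerate}
These variables and clusters remain different for every choice of coefficients. In particular, the denominator conjecture is false even for cluster variables, and the uniqueness conjecture is false.
\end{theorem}

\begin{proof}
(i) Start from $\Sigma_4$, and put $b=x_{2,4}$ and $b'=x_{2,5}$. We will not mutate at these two variables. For $p\in\{1,3\}$, put $w_{p,0}=x_{p,4}$ and $w_{p,1}=x_{p,5}$. Mutating alternately at these two vertices, let $w_{p,k+2}$ be the variable that replaces $w_{p,k}$. The pairs of vertices for $p=1$ and $p=3$ are not adjacent, so mutating in one pair does not affect the arrows at the other. We thus obtain seeds $\Sigma(i,j)$, for $i,j\geq0$, with clusters
\[ \{w_{1,i},\,w_{1,i+1},\,w_{3,j},\,w_{3,j+1},\,b,\,b',\,u\}. \]

We first find their exchange relations. Fix $p$, and consider a seed containing $w_{p,k}$ and $w_{p,k+1}$. It has arrows $w_{p,k}\rightrightarrows w_{p,k+1}$. For any other vertex $z$, let $\beta_k(z)$ be the signed number of arrows from $z$ to $w_{p,k}$. The signed number from $z$ to $w_{p,k+1}$ is then $-\beta_{k-1}(z)$, and we take this as the definition of $\beta_{-1}$. The mutation rule gives
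\[ \beta_{k+1}=2[\beta_k]_+-\beta_{k-1}. \]
By Lemma~\ref{l:belt}, the pair $(\beta_{-1},\beta_0)$ is $(1,1)$ for $u$, $(0,1)$ for $b'$, $(1,0)$ for $b$, $(4,5)$ for $y_{p,0}$ and $(3,4)$ for $y_{p,1}$. It is $(0,0)$ for all other $z$. Hence
\[ \beta_k(u)=1,\qquad \beta_k(b')=k+1,\qquad \beta_k(y_{p,0})=k+5,\qquad \beta_k(y_{p,1})=k+4, \]
while $\beta_0(b)=0$ and $\beta_k(b)=k-2$ for $k\geq1$. The exchange relations are therefore
\begin{equation}\label{eq:twist}
\begin{aligned}
w_{p,0}w_{p,2}&=Y_{p,4}\,u\,b'+w_{p,1}^2,\\
w_{p,1}w_{p,3}&=Y_{p,5}\,u\,(b')^2+b\,w_{p,2}^2,\\
w_{p,k}w_{p,k+2}&=Y_{p,k+4}\,u\,(b')^{k+1}b^{k-2}+w_{p,k+1}^2\qquad(k\geq2).
\end{aligned}
\end{equation}

Since $\beta_k(u)>0$, mutation at $w_{p,k}$ changes the arrows between $u$ and a vertex $z$ outside the pair only when $\beta_k(z)<0$. This happens just once for each $p$, namely for $z=b$ and $k=1$, and it adds one arrow $u\to b$. So for $i,j\geq2$, mutating $\Sigma(i,j)$ at $u$ gives a cluster variable $z_{ij}$ with
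\begin{equation}\label{eq:z}
u\,z_{ij}=y_u\,w_{1,i+1}w_{3,j+1}+b^2\,w_{1,i}w_{3,j}.
\end{equation}

Now we use the grading. In each relation \eqref{eq:twist}, the frozen variables form the factor $Y_{p,k+4}$ of $M^{\mathrm{in}}$, and $E(Y_{p,k+4})\leq0$ by Proposition~\ref{p:G}(ii). By Proposition~\ref{p:adapted}(ii) and induction, $G$ is adapted to every $\Sigma(i,j)$. From the initial seed we have $\deg_G(y_u)=-(\theta_1+\theta_3)\cdot G=-2\cdot\one$, so $E(y_u)=h(y_u)+2\cdot\one\geq0$. Proposition~\ref{p:adapted}(i), applied to \eqref{eq:z}, gives
\[ h(z_{ij})=\ind(z_{ij})\cdot G+h(y_u)+2\cdot\one. \]

To find the index, use the second monomials in \eqref{eq:twist}. They give
\[ \ind(w_{p,k})=e_{p,0}+(k+4)\theta_p+(k-2)\ind(b)\qquad(k\geq2), \]
and then \eqref{eq:z} gives
\[ \ind(z_{ij})=e_{1,0}+e_{3,0}-e_u+(i+4)\theta_1+(j+4)\theta_3+(i+j-2)\ind(b). \]
Since $\theta_1\cdot G=\theta_3\cdot G$, the vector $h(z_{ij})$ depends only on $s=i+j$. Explicitly,
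\[ h(z_{ij})=h(x_{1,4})+h(x_{3,4})+(s+2)\one+(s-2)h(b)-h(u)+h(y_u). \]
By Lemma~\ref{l:table}, both halves of $h(x_{1,4})+h(x_{3,4})$ equal $(4,4,4;2,2,2;0)$. Also $d(b)=(2,3,2;1,2,1;0)$ and $f(b)=(2,4,2;1,2,1;0)$. This gives the stated vectors.

It remains to see that the $z_{ij}$ with $2\leq i\leq s-2$ and $j=s-i$ are different. Consider the $w_{1,2}$-coordinate of local denominator vectors for $\Sigma(2,2)$. It vanishes for $u$, $b$, $b'$ and the $w_{3,k}$. By \eqref{eq:twist}, it equals $k-3$ for $w_{1,k}$ with $k\geq2$. By \eqref{eq:z}, it equals $i-2$ for $z_{ij}$. Remark~\ref{r:coeffs} now applies.

\medskip
(ii) In the seed $\Sigma_4$ for $Q_2^+$, the vertices $x_{1,4}$, $x_{2,4}$ and $v$ are pairwise non-adjacent, and each receives one arrow from $u$. Call them the first, second and third leaf. For $\sigma\in\{0,1\}^3$, mutate at the leaves $l$ with $\sigma_l=1$ and then at $u$, and let $z_\sigma$ be the last variable obtained.

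As in the proof of Lemma~\ref{l:belt}, mutation at $x_{p,4}$ replaces the arrows $x_{p,5}\to u\to x_{p,4}$ by $x_{p,6}\to u\to x_{p,5}$, and changes no other arrow at $u$. Mutation at $v$ produces a variable $v'$ and only reverses the arrows at $v$. Hence
\[ u\,z_\sigma=y_u\,x_{1,5+\sigma_1}x_{2,5+\sigma_2}(v')^{\sigma_3}+x_{1,4+\sigma_1}x_{2,4+\sigma_2}v^{1-\sigma_3}. \]
By Proposition~\ref{p:G}, for $n,n'\geq4$ the vector $h(x_{1,n}x_{2,n'})$ depends only on $n+n'$. So \eqref{eq:trop} gives
\begin{equation}\label{eq:twins}
h(z_{100})=h(z_{010})\qquad\text{and}\qquad h(z_{101})=h(z_{011}).
\end{equation}

Now regard $x_{1,5}$ and $x_{2,5}$ as frozen. The remaining quiver has type $\mathsf{D}_4$, with source $u$. By Proposition~\ref{p:finite}, its cluster variables are determined by their local denominator vectors for $\Sigma_4$. We write these vectors with the $u$-coordinate first and the leaves after it, so that $z_\sigma$ has vector $(1;\sigma)$.

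Starting from $\Sigma_4$, mutate at the centre, then at each of the three leaves, and then at the centre again. Each of these mutations is at a sink or source of the $\mathsf{D}_4$ quiver. The local vectors produced are, in order,
\[ (1;000),\quad (1;100),\quad (1;010),\quad (1;001),\quad (2;111). \]
So we reach a cluster $\{w,z_{100},z_{010},z_{001}\}$, where $w$ has vector $(2;111)$. A further mutation at the first leaf produces $(2;111)-(1;100)=(1;011)$. Mutating at the second leaf instead produces $(1;101)$. Thus
\[ \{w,\,z_{011},\,z_{010},\,z_{001},\,x_{1,5},\,x_{2,5}\}\qquad\text{and}\qquad\{w,\,z_{101},\,z_{100},\,z_{001},\,x_{1,5},\,x_{2,5}\} \]
are both clusters. They are different by Remark~\ref{r:coeffs}. By \eqref{eq:twins}, matching their elements in the order written preserves $h$.
\end{proof}

We record some consequences.

\begin{remark}\leavevmode
\begin{enumerate}[label=(\roman*)]
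\item The bijection in Theorem~\ref{t:main}(ii) interchanges the labels of the first two leaves. Five alternating mutations at two vertices joined by a single arrow return the same seed with those two labels interchanged. Each leaf is joined to the centre by a single arrow, so the labels of the $\mathsf{D}_4$ quiver can be permuted freely by mutations. Hence the two clusters also occur with equal matrices as \emph{labelled} clusters.
\item Taking a disjoint union of $N$ copies of $Q_2^+$ gives $2^N$ clusters with the same denominator matrix and the same $F$-matrix.
\item For a non-degenerate potential, the $f$-vector of a non-initial cluster variable is the dimension vector of the corresponding representation of the Jacobian algebra \cite{DWZ}. So for $Q_3$ there is no bound on the number of these representations that share a dimension vector.
\end{enumerate}
\end{remark}

\section{Examples of coincident denominators}

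\subsection{Ranks four and five}

For a single coincidence it is enough to take $r=2$, and fewer mutations are needed.

\begin{example}
Write $a_n=x_{1,n}$ and $b_n=x_{2,n}$ for the variables of $Q_2$, and set the frozen variables to $1$. Then
\[ a_{n}a_{n+2}=a_{n+1}^2+ub_{n+1}\qquad\text{and}\qquad b_{n}b_{n+2}=b_{n+1}^2+ua_{n+1}. \]
By Lemma~\ref{l:table}, the denominators are as follows.
\[
\begin{array}{c|ccc}
 & n=2 & n=3 & n=4\\ \hline
a_n & a_0 & a_0^2b_0a_1 & a_0^3b_0^2a_1^2b_1\\
b_n & b_0 & a_0b_0^2b_1 & a_0^2b_0^3a_1b_1^2
\end{array}
\]
The monomials $a_4b_3$ and $a_3b_4$ belong to the cluster of $\Sigma_3$, and both have denominator $a_0^4b_0^4a_1^2b_1^2$. This persists when $u$ is deleted. So the denominator conjecture for monomials fails in rank four, for the oriented $4$-cycle with multiplicities $2,1,2,1$.

Now keep $u$. Mutating $\Sigma_2$ at one of $a_2$ and $b_2$, and then at $u$, gives the cluster variables
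\[ \frac{a_4b_3+a_3b_2}{u}\qquad\text{and}\qquad\frac{a_3b_4+a_2b_3}{u}. \]
Both have denominator $a_0^4b_0^4a_1^2b_1^2u$, so the conjecture for variables fails in rank five. These two variables are distinguished by a torsion grading. The assignments $\deg a_n=n$, $\deg b_n=-n$ and $\deg u=0$ define a $\Z/3\Z$-grading, for which they have degrees $1$ and $-1$.
\end{example}

\subsection{Grassmannians}

The homogeneous coordinate ring of $\Gr(k,n)$ has a seed of Pl\"ucker coordinates whose unfrozen quiver is a $(k-1)\times(n-k-1)$ grid, with every unit square an oriented cycle \cite{Scott}. When $4\leq k\leq n-4$, we may choose a $3\times3$ block in this grid and treat all other vertices as frozen. Name the centre of the block $C$, the midpoints of its sides $N,E,S,W$, and its corners $NE,NW,SE,SW$. At each vertex of the block, one exchange monomial involves the horizontal neighbours and the other the vertical ones. Mutating at all four midpoints, or at all five other vertices, reverses every arrow of the block and creates no others within it.

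\begin{proposition}\label{p:Gr}
For $4\leq k\leq n-4$, two different cluster monomials for $\Gr(k,n)$ have the same denominator vector with respect to this seed.
\end{proposition}

\begin{proof}
Put $\mu=e_N+e_E+e_S+e_W$. Mutating at the midpoints gives variables with denominator vectors $e_N,e_E,e_S,e_W$. Mutating next at the other five vertices gives $e_C+\mu$ at the centre and $e_{NE}+e_N+e_E$ at $NE$, and similarly at the other corners.

Now mutate at the midpoints again, obtaining variables $z_N,z_E,z_S,z_W$. Then
\[ d(z_N)=\max(e_{NE}+e_{NW}+2e_N+e_E+e_W,\ e_C+\mu)-e_N=e_{NE}+e_{NW}+e_C+\mu, \]
and the other three are obtained by rotation. Hence
\[ d(z_Nz_S)=e_{NE}+e_{NW}+e_{SE}+e_{SW}+2e_C+2\mu=d(z_Ez_W).\qedhere \]
\end{proof}

These are the two exchange monomials at the centre, up to factors from outside the block. So, on the block, the denominator vector satisfies the grading condition at $C$.

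We finish by turning this relation into an example for cluster variables. It shows that their failure also occurs in cluster algebras with a maximal green sequence.

\begin{example}
Take the $3\times3$ grid on its own, without coefficients, in the seed reached after the first two rounds of mutation above. Add vertices $u$ and $t$, with arrows
\[ N,E,S,W\to u,\qquad u\to t,\qquad C\to t. \]
Call this rank eleven seed $\Sigma$. The grid has a maximal green sequence \cite{Keller}, and all arrows between the grid and the quiver $u\to t$ leave the grid. Such a triangular extension again has a maximal green sequence \cite{CaoLi}.

As initial seed, take the one obtained from $\Sigma$ by mutating at the sink $t$ and then undoing the two rounds. The grid variables of $\Sigma$ then have the denominator vectors found above. The variable at $u$ is initial, and the variable at $t$ has $d(t)=e_t+e_C+\mu$.

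Mutate $\Sigma$ at $N$ and $S$, and then at $u$, to obtain a variable $z$. Then
\[ uz=M+t\,z_Nz_S, \]
where $M$ is the product of the variables of $\Sigma$ at $E$ and $W$ with either the four corner variables or the square of the central one. In both cases
\[ d(M)\leq e_{NE}+e_{NW}+e_{SE}+e_{SW}+2e_C+3\mu\leq d(t\,z_Nz_S). \]
So $d(z)=e_u+d(t)+d(z_Nz_S)$. Using $E$ and $W$ in place of $N$ and $S$ gives a variable $\tilde z$ with $d(\tilde z)=e_u+d(t)+d(z_Ez_W)$, and this equals $d(z)$. The local denominator vectors of $z$ and $\tilde z$ for $\Sigma$ are $e_u+e_N+e_S$ and $e_u+e_E+e_W$, so $z\neq\tilde z$.
\end{example}

\end{document}
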